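\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[Nilpotent Configurations in the Primes]{Polynomial Configurations in the
Primes for Nilpotent Groups of Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
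\maketitle

\begin{abstract}
Let $\Phi_1,\ldots,\Phi_k$ be polynomial maps of the form
$\Phi(x,n)_j=x_j+P_j(x_1,\ldots,x_{j-1},n)$ with $P_j(x,0)=0$. Such maps generate a
nilpotent group, which is in general not commutative. We show that every relatively
dense set of points with prime coordinates, in a box $\prod_j[1,N^{a_j}]$ adapted to
the maps, contains a configuration $x,\Phi_1(x,n),\ldots,\Phi_k(x,n)$ with
$n\leq N^{\varepsilon}$ and $n+1$ prime. In particular, Leibman's nilpotent
Szemer\'edi theorem holds for unitriangular matrices with prime entries.
\end{abstract}

\section{Introduction}

Leibman showed in 1998 that the commutativity hypothesis in the polynomial
Szemer\'edi theorem of Bergelson and Leibman \cite{BL} can be weakened to nilpotency.

\begin{theorem}\cite{Le1}\label{Leib}
Suppose that the invertible measure preserving transformations $T_1,\ldots,T_l$ of a
probability space $(X,\mu)$ generate a nilpotent group. If $p_{ij}\in\bbZ[n]$ vanish
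at $0$ and $\mu(E)>0$, then
$$\liminf_{N\to\infty}\frac1N\sum_{n=1}^N
\mu\Big(\bigcap_{i=1}^k\big(T_1^{p_{i1}(n)}\cdots T_l^{p_{il}(n)}\big)^{-1}E\Big)>0.$$
\end{theorem}

Many consequences of the commutative case have been carried over to relatively dense
subsets of the set $\bbP$ of primes. Green and Tao \cite{GT1} found arithmetic
progressions in such sets, and Tao and Ziegler \cite{TZ1} found polynomial
progressions. Linear configurations in $\bbP^d$ were obtained by Cook, Magyar and
Titichetrakun \cite{CMT}, by Tao and Ziegler \cite{TZ2}, and by Fox and Zhao
\cite{FZ}. L\^e and Wolf \cite{LW} and Le and L\^e \cite{LL} showed that the step in
these theorems can be a shifted prime. All of these results concern translations.
They leave open whether the primes contain the configurations that come from
noncommuting transformations.

\begin{definition}
Fix real numbers $0<a_1\leq\cdots\leq a_d$. A map $\Phi(x,n)=x+P(x,n)$, with
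$P=(P_1,\ldots,P_d)$ and $P_j\in\bbQ[x_1,\ldots,x_d,n]$, is {\bf triangular} if every
monomial $x_1^{\alpha_1}\cdots x_d^{\alpha_d}n^l$ occurring in $P_j$ has $l\geq1$ and
$\alpha_1a_1+\cdots+\alpha_da_d<a_j$.
\end{definition}

The inequality ensures that $\Phi(\cdot,n)$ nearly preserves the box
$\prod_j[1,N^{a_j}]$, and it forces $P_j$ to involve only $x_1,\ldots,x_{j-1}$ and
$n$. Conversely, any map with $P_j=P_j(x_1,\ldots,x_{j-1},n)$ and $P_j(x,0)=0$ is
triangular once the $a_j$ increase fast enough. We prove that Theorem \ref{Leib}
transfers to the primes for all such maps.

\begin{theorem}\label{Main}
Let $\Phi_1,\ldots,\Phi_k$ be distinct triangular maps, let $\delta,\varepsilon>0$,
and let $N$ be sufficiently large. Suppose that
$$A\subseteq\bbP^d\cap\prod_{j=1}^d[1,N^{a_j}]\qquad\text{and}\qquad
|A|\geq\delta\prod_{j=1}^d\pi(N^{a_j}).$$
Then there are $x\in A$ and $1\leq n\leq N^{\varepsilon}$, with $n+1$ prime, such that
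$\Phi_1(x,n),\ldots,\Phi_k(x,n)$ are distinct points of $A$. The same holds with
$n-1$ in place of $n+1$.
\end{theorem}

The simplest noncommutative instance, with $(a_1,a_2)=(1,2)$, is the configuration
$(p,q)$, $(p+n,q)$, $(p,q+np)$. Larger families give new statements even about the
full set of primes, as far as we know. For example, for each $k$ there are infinitely
many triples $p,q,n\geq1$ such that $p+in$ and $q+inp^j$ are prime for all
$0\leq i,j\leq k$. If we give the $(i,j)$ entry of a unitriangular matrix the exponent
$j-i$, then multiplication by a polynomial matrix $g(n)$ with $g(0)=\mathrm{Id}$ is a
triangular map. This gives the following.

\begin{corollary}
Let $g_1(n),\ldots,g_k(n)$ be upper unitriangular $r\times r$ matrices over $\bbQ[n]$
with $g_i(0)=\mathrm{Id}$. Let $U_N$ be the set of upper unitriangular matrices whose
$(i,j)$ entry is a prime at most $N^{j-i}$ for all $i<j$. For $\delta,\varepsilon>0$
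and large $N$, every subset of $U_N$ with at least $\delta|U_N|$ elements contains
$x,g_1(n)x,\ldots,g_k(n)x$ for some $x$ and some $1\leq n\leq N^\varepsilon$ with
$n+1$ prime.
\end{corollary}

The closest earlier work is that of Lott, Magyar, Petridis and Pintz \cite{LMPP}. They
treat polynomial translations of $\bbP^d$ that satisfy a general position condition,
and they expect that condition to be unnecessary. Translations are the special case of
Theorem \ref{Main} in which $P$ does not involve $x$. Under their condition they
obtain a polylogarithmic bound on $n$, which our method does not give.

We use the sampling argument of Fox and Zhao \cite{FZ}. It needs a majorant for the
primes that satisfies correlation estimates up to an order determined by the density
of $A$ relative to that majorant. For the usual sieve majorants this is circular,
because the density tends to zero as the order grows. In the linear case the primes can
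serve as their own majorant. For general polynomials that would require unproved cases
of the Bateman--Horn conjecture, as is noted in \cite{FZ,LMPP}. We show instead that
a single sieve majorant satisfies the polynomial correlation estimates of \emph{every}
order.

To do so we follow the plan used for polynomial ergodic averages by Host and Kra
\cite{HK}, Leibman \cite{Le2} and Johnson \cite{J}. Bergelson's PET-induction
\cite{Be}, run in several variables, bounds the average by a uniformity norm, and the
problem is then settled on nilmanifolds. Having several variables is what lets us
handle noncommuting maps: we take differences in $x_1,\ldots,x_{j-1}$ as well as in
the step, until the shifts of $x_j$ are small. The treatment of unbounded functions in
the induction is due to Tao and Ziegler \cite{TZ1}. The majorant is the Brun--Hooley
sieve \cite{Ho,FH}, which has the useful property of being dominated by its own tails.
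Correlations of a divisor sum were obtained from nilsequences and an auxiliary majorant
by Matthiesen \cite{Ma}, and sieves have been combined with nilsequences in
\cite{ST,BST}. Our way of making the step a shifted prime is modelled on \cite{BLZ}.

\section{Preliminaries}

We write $[Y]=\{1,\ldots,\lfloor Y\rfloor\}$, $\bbE$ for an average, and $\|\alpha\|$
for the distance from $\alpha$ to $\bbZ$. Asymptotic notation refers to $N\to\infty$.
Implied constants and rates may depend on fixed data, such as polynomials and
nilmanifolds. They never depend on $A$, on residue classes, or on the functions being
averaged.

\subsection{Nilsystems}
We use the terminology of \cite{GT3}. A filtered nilmanifold $G/\Gamma$ has
{\bf complexity} at most $R$ if it is equipped with an $R$-rational adapted Mal'cev
basis. A horizontal character is regarded as a continuous homomorphism
$\xi\colon G\to\bbR$ with $\xi(\Gamma)\subseteq\bbZ$. For a polynomial sequence $g$,
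we say that $(g(n)\Gamma)_{n\in[Y]}$ is {\bf totally $\delta$-equidistributed} if
$|\bbE_{n\in P}\Psi(g(n)\Gamma)|\leq\delta\|\Psi\|_{\Lip}$ for every $\Psi$ of mean
zero and every progression $P\subseteq[Y]$ with at least $\delta Y$ terms. In this
subsection the exponents $O(1)$ depend only on the dimension and on the degree $D$.

\begin{theorem}\cite{GT3,GT4}\label{Nil}
Let $0<\delta<1/2$.
\begin{enumerate}
\item Suppose that $G/\Gamma$ has complexity at most $1/\delta$ and that
$|\bbE_{n\in[Y]}\Psi(g(n)\Gamma)|>\delta\|\Psi\|_{\Lip}$ for some $\Psi$ of mean zero.
Then there is a nontrivial horizontal character $\xi$ of size at most
$\delta^{-O(1)}$ such that, for $1\leq j\leq D$, the coefficient of $n^j$ in
$\xi(g(n))$ is within $\delta^{-O(1)}Y^{-j}$ of an integer.
\item Let $1\leq j\leq D$. Suppose that $\|\alpha e^j\|\leq\eta$ for at least
$\delta E$ integers $e\in[E]$, where $\eta\leq\delta^{C}$ for a suitable $C=O(1)$. Then
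$\|\kappa\alpha\|\leq\eta\delta^{-O(1)}E^{-j}$ for some positive integer
$\kappa\leq\delta^{-O(1)}$.
\item Fix $G/\Gamma$ and $B\geq1$. Let $|\Psi|\leq1$ have bounded Lipschitz norm and
let $Y$ be large. For every $g$ there are $R$ with
$\log Y\leq R\leq(\log Y)^{O_B(1)}$ and a partition of $[Y]$ into progressions
$\{n_0+qn:n\in[Y']\}$, with $q\leq R$ and $Y'\geq Y/R^{O(1)}$, on each of which
$$\Psi(g(n_0+qn)\Gamma)=\Psi'(g'(n)\Gamma')+O(1/\log Y).$$
Here $G'/\Gamma'$ has no larger dimension or degree than $G/\Gamma$, its complexity
and $\|\Psi'\|_{\Lip}$ are at most $R^{O(1)}$, $|\Psi'|\leq1$, and
$(g'(n)\Gamma')_{n\in[Y']}$ is totally $R^{-B}$-equidistributed.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 2.9]{GT3} combined with \cite[Lemma 3.2]{GT4}. Part (2)
combines \cite[Lemmas 3.3 and 3.4]{GT4}. Part (3) is the factorization theorem
\cite[Theorem 1.19]{GT3} in the form derived in \cite[Section 2]{GT4}. The next
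statement is the Type I estimate of \cite{GT4}, with arbitrary residue classes.

\begin{corollary}\label{TypeI}
There is $C=O(1)$ with the following property. Let $0<\delta<1/2$ and
$Y\geq\delta^{-C}$. Let $|\Psi|\leq2$ have mean zero, and let $\|\Psi\|_{\Lip}$ and the
complexity be at most $1/\delta$. If $(g(n)\Gamma)_{n\in[Y]}$ is totally
$\delta^C$-equidistributed, then
$$\sum_{e\leq Y^{1/2}}\max_c\Big|\sum_{n\in[Y],\ n\equiv c\ (e)}
\Psi(g(n)\Gamma)\Big|\ll\delta Y\log Y.$$
\end{corollary}

\begin{proof}
It is enough to show that, for $1\leq E\leq Y^{1/2}$, fewer than $\delta E$ moduli
$e\in[E,2E)$ have a class on which the mean of $\Psi(g(n)\Gamma)$ exceeds $\delta$ in
absolute value. Suppose not, and write such a class as $\{c_e+en:n\in[Y_e]\}$ with
$|c_e|\leq e$ and $Y_e\geq Y/4E$. Apply Theorem \ref{Nil}(1) to each sequence
$g(c_e+en)$. By the pigeonhole principle one character $\xi$ serves for
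$\delta^{O(1)}E$ of the moduli. Writing $\xi(g(n))=\sum_i\alpha_in^i$, we have for
these $e$
\begin{equation}\label{coef}
\Big\|e^j\sum_{i\geq j}\binom ij c_e^{i-j}\alpha_i\Big\|\leq\delta^{-O(1)}(E/Y)^j
\qquad(1\leq j\leq D).
\end{equation}
We show by downward induction on $j$ that some positive integer
$\kappa\leq\delta^{-O(1)}$ satisfies $\|\kappa\alpha_i\|\leq\delta^{-O(1)}Y^{-i}$ for
all $i\geq j$. Assume this for $i>j$, and multiply \eqref{coef} by $\kappa$. The terms
with $i>j$ are then within $\delta^{-O(1)}(E/Y)^i$ of integers, so
$\|\kappa\alpha_je^j\|\leq\delta^{-O(1)}(E/Y)^j$. Since $E/Y\leq\delta^{C/2}$, Theorem
\ref{Nil}(2) applies and completes the step.

Thus $\kappa\xi(g(n))$ stays within $1/10$ of $\kappa\xi(g(0))$ modulo $1$ for
$n\leq\delta^{O(1)}Y$. The function $\exp(2\pi i\kappa\xi)$ has mean zero and Lipschitz
norm at most $\delta^{-O(1)}$. For large $C$ this contradicts total equidistribution.
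\end{proof}

\subsection{The Gowers norms}
For a finitely supported $f\colon\bbZ\to\bbR$ and an interval $\cJ$, put
$$\|f\|_{U^s}^{2^s}=\sum_{n\in\bbZ,\ v\in\bbZ^s}\ \prod_{\iota\in\{0,1\}^s}
f(n+\iota\cdot v),\qquad
\|f\|_{U^s(\cJ)}=\frac{\|f1_{\cJ}\|_{U^s}}{\|1_{\cJ}\|_{U^s}}.$$
For $s\geq2$ these norms satisfy the Gowers--Cauchy--Schwarz inequality, their complex
versions are invariant under multiplication by linear phases, and
$|\bbE_{\cJ}f|\ll\|f\|_{U^s(\cJ)}\ll\|f\|_{U^{s+1}(\cJ)}$; see
\cite[Appendix B]{GT2}. We need the inverse theorem of Green, Tao and Ziegler
\cite{GTZ} in the relative form due to Dodos and Kanellopoulos.

\begin{theorem}\cite[Theorem 5.1]{DK}\label{Inv}
For $s\geq2$ and $\eta>0$ there are $\eta'>0$ and a finite list of nilmanifolds with
the following property. Suppose that $|f|\leq\omega$ on an interval $\cJ$, that
$\|\omega-1\|_{U^{2s}(\cJ)}\leq\eta'$, and that $\|f\|_{U^s(\cJ)}\geq\eta$. Then
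$$|\bbE_{n\in\cJ}f(n)\Psi(g(n)\Gamma)|\geq\eta'$$
for a nilmanifold on the list, a polynomial sequence $g$, and a function
$|\Psi|\leq1$ with $\|\Psi\|_{\Lip}\leq1/\eta'$.
\end{theorem}

In \cite{DK} the majorant is defined on a cyclic group containing $\cJ$. The form above
follows by setting $\omega=1$ outside $\cJ$.

\subsection{Scales and separated families}
Fix $0<\gamma<1$, and put
$$M=\lfloor N^\gamma\rfloor,\qquad w=\log\log\log M,\qquad
W=\prod_{p\leq w}p=N^{o(1)}.$$
We use the following case of the theorem on linear equations in primes.

\begin{theorem}\cite[Theorem 5.1]{GT2}, \cite{GT4,GTZ}\label{Lin}
Let $\lambda_1,\ldots,\lambda_l$ be pairwise nonproportional linear forms in two
variables with positive integer coefficients. For either choice of sign,
$$\bbE_{m\in(M/2,M]^2}\prod_{i=1}^l\frac{\phi(W)}{W}
\log(W\lambda_i(m)\pm1)\,1_{\bbP}(W\lambda_i(m)\pm1)=1+o(1).$$
\end{theorem}

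A {\bf variable of scale} $a>0$ is one that is averaged over a progression of common
difference $W$ with $N^{a+o(1)}$ terms, all of size at most $N^{a+o(1)}$. Different
variables are averaged independently. The scale of a monomial is the sum of the scales
of its factors, and the scale of a polynomial is the largest scale of its monomials.
All polynomials are independent of $N$.

Suppose that $y$ is a variable, and that $p$ is a polynomial in the other variables
whose values are multiples of $W$ and whose scale is less than that of $y$. We call the
substitution $y\mapsto y+p$ a {\bf shift}. It alters a proportion $O(N^{-c})$ of the
range of $y$, for some $c>0$. So a shift changes the average of a function bounded by
$N^{o(1)}$ by only $o(1)$.

\begin{definition}
A finite family of integer polynomials is {\bf separated} if the following hold.
\begin{enumerate}
\item Each has the form $ct+G$, where $t$ is one of the variables, $c$ is a nonzero
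integer, and $G$ does not involve $t$.
\item No two are proportional.
\item Their values on the range of the variables are coprime to $W$.
\end{enumerate}
\end{definition}

Let $\bv$ be a set of variables. To {\bf double} a family in $\bv$, we keep one copy of
each member that does not involve $\bv$. We replace every other member by two copies,
written in independent duplicates $\bv^0,\bv^1$ of $\bv$. The double of a separated
family is separated, since a polynomial that involves $\bv^0$ cannot be proportional to
one that does not, and likewise for $\bv^1$.

\subsection{The sieve majorant}
Put $\rho=\gamma/40$ and $z_i=N^{\rho/2^i}$ for $i\geq0$. Let $\cP_i$ be the set of
primes with $\max(w,z_{i+1})<p\leq z_i$. By Mertens' theorem,
$\sum_{p\in\cP_i}1/p\leq1$ for large $N$. Let $r_i(y)$ be the number of primes of
$\cP_i$ that divide $y$, and put
$$\theta_i(y)=\sum_{l=0}^{2i+2}(-1)^l\binom{r_i(y)}{l}.$$
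This equals $1$ when $r_i(y)=0$, and $\binom{r_i(y)-1}{2i+2}$ otherwise. Hence
\begin{equation}\label{theta}
1_{r_i=0}\leq\theta_i\leq1_{r_i=0}+\binom{r_i}{2i+3},\qquad\theta_i\leq2^{r_i}.
\end{equation}
Let $\bar\theta_i$ be the mean of the periodic function $\theta_i$. For $I\geq0$ define
$$\nu_I=\prod_{i\geq I}\frac{\theta_i}{\bar\theta_i},\qquad\nu=\nu_0,\qquad
D_I=\prod_{i\geq I}z_i^{2i+2}=N^{\rho(4I+8)/2^I}.$$
Thus $D_0=N^{\gamma/5}$, and the exponent of $D_I$ tends to $0$ as $I\to\infty$.

\begin{lemma}\label{Basic}
Fix $I\geq0$.
\begin{enumerate}
\item We have $\nu_I(y)=\sum_{e\leq D_I}c_e1_{e\mid y}$, where $|c_e|\ll\log N$ and
$c_e=0$ unless $e$ is coprime to $W$.
\item If $0<|y|\leq N^{O(1)}$, then $\nu_I(y)\leq N^{o(1)}$ and
$\nu(y)\leq C_I\nu_I(y)$, where $C_I\geq1$ is independent of $N$.
\item If $y>N^\rho$ is prime, then $\nu(y)\geq c_0\rho\frac{\phi(W)}W\log N$, where
$c_0>0$ is absolute.
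\end{enumerate}
\end{lemma}

\begin{proof}
Put $V_i=\prod_{p\in\cP_i}(1-1/p)$. By \eqref{theta},
$$1/8\leq V_i\leq\bar\theta_i\leq V_i+1/(2i+3)!.$$
So $\prod_{i\geq I}\bar\theta_i$ is comparable to $\prod_{i\geq I}V_i$, with absolute
constants, and Mertens' theorem gives (3). The function $\theta_i(y)$ is the sum of the
M\"obius function over the divisors of $y$ made of at most $2i+2$ primes of $\cP_i$.
This gives (1), and the divisor bound gives the first part of (2). Finally, $y$ has at
most $\log|y|/\log z_I=O_I(1)$ prime factors above $z_I$. Hence
$\prod_{i<I}\theta_i(y)/\bar\theta_i=O_I(1)$, which completes (2).
\end{proof}

We will twice use the following comparison. Fix $J$. For $p\in\cP_i$ let $S_p,S_p'$ be
random subsets of $[J]$, independent as $p$ varies, each nonempty with probability
$O(1/p)$. Suppose that their laws are at total variation distance at most $\eta_p$. If
$0\leq H((S_p)_p)\leq\prod_p2^{|S_p|}$, then
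\begin{equation}\label{swap}
|\bbE H((S_p)_p)-\bbE H((S'_p)_p)|\ll\sum_{p\in\cP_i}\eta_p,
\end{equation}
uniformly in $i$. Indeed, exchanging the sets at a single prime $p$ costs
$O\big(\eta_p\prod_{p'\in\cP_i}(1+O(1/p'))\big)=O(\eta_p)$.

\begin{lemma}\label{Corr}
Let $F_1,\ldots,F_J$ be a separated family. Let $I$ be sufficiently large in terms of
$J$ and the least scale of a variable.
\begin{enumerate}
\item We have $\bbE\prod_\alpha\nu_I(F_\alpha)=1+o(1)$. This remains true for the
average over any finite set of which only a proportion $N^{-c}$ is moved outside the
set by adding $W$ to any one coordinate, provided $D_I^{3J}\leq N^c$.
\item Suppose that $F_1,\ldots,F_l$ do not involve a set $\bv$ of variables and that
each of $F_{l+1},\ldots,F_J$ does. If $B$ is independent of $\bv$ and
$|B|\ll\prod_{\alpha\leq l}\nu_I(F_\alpha)$, then
$\bbE\,B\prod_{\alpha>l}\nu_I(F_\alpha)=\bbE B+o(1)$.
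\end{enumerate}
\end{lemma}

\begin{proof}
(1) We prove the second form, which includes the first. Expand the product by Lemma
\ref{Basic}(1). Each of the at most $D_I^J$ terms depends on the variables modulo some
$e\leq D_I^J$ coprime to $W$. By averaging over translations by multiples of $W$, we
see that the variables are uniform modulo $e$ up to $O(eN^{-c})$ in total variation.
So, with total error $o(1)$, we may take them to be uniform and independent modulo each
prime $p>w$.

Let $S_p=\{\alpha:p\mid F_\alpha\}$. Each $\alpha$ lies in $S_p$ with probability
$1/p$. Two distinct indices $\alpha,\alpha'$ both lie in $S_p$ with probability
$O(p^{-2})$. To see this, solve $F_\alpha=ct+G=0$ for $t$ and substitute into
$F_{\alpha'}$. The result is a nonzero polynomial, because $F_\alpha$ and $F_{\alpha'}$
are irreducible and not proportional. It therefore vanishes modulo $p$ with probability
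$O(1/p)$.

It follows that $S_p$ is at distance $O(p^{-2})$ from a random set containing each
index independently with probability $1/p$. By \eqref{theta} and \eqref{swap},
$$\bbE\prod_\alpha\frac{\theta_i(F_\alpha)}{\bar\theta_i}
=1+O\Big(\sum_{p\in\cP_i}p^{-2}\Big).$$
Different blocks $\cP_i$ are independent, so the product over $i\geq I$ is $1+O(1/w)$.

(2) By the Cauchy--Schwarz inequality and (1), it suffices to show that
$$\bbE\prod_{\alpha\leq l}\nu_I(F_\alpha)
\Big(\bbE_{\bv}\prod_{\alpha>l}\nu_I(F_\alpha)-1\Big)^2=o(1).$$
Expand the square and apply (1) to the family doubled in $\bv$ and to its subfamilies.
The result is $1-2+1+o(1)$.
\end{proof}

\subsection{Reduction to a correlation estimate}
In Lemma \ref{Corr} the majorant depends on the number of polynomials. The main theorem
follows from the next proposition, in which it does not.

\begin{proposition}\label{Key}
Let $\bt=(t_1,\ldots,t_r)$ and $y$ be variables of scale at least $\gamma$, with $y$
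coprime to $W$. Let $p_1,\ldots,p_l\in\bbZ[\bt]$ have scale less than that of $y$, take
values divisible by $W$, and have nonconstant pairwise differences. Let
$B(\bt)=\prod_\alpha\psi_\alpha(G_\alpha(\bt))$, where the $G_\alpha$ form a separated
family and $|\psi_\alpha|\leq\nu$. Then
$$\bbE_{\bt,y}\,B(\bt)\prod_{i=1}^l\nu(y+p_i(\bt))=\bbE_{\bt}B(\bt)+o(1).$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}, assuming Proposition \ref{Key}]
We treat $n+1$; for $n-1$ only a sign changes. Give $x_j$ scale $a_j$. Choose
$\gamma<\min(1,\varepsilon,a_1)$ so small that, when $n$ has scale $\gamma$, the $j$th
coordinate of each $\Phi_i(x,n)-x$ has scale less than $a_j$.

\emph{Density.} Discard from $A$ the negligible set of points with a coordinate at most
$N^\rho$. Some class $b$ modulo $W$ then contains at least a proportion $\phi(W)^{-d}$
of $A$, and each $b_j$ is coprime to $W$. Let $x_j$ range over the integers in
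$[1,N^{a_j}]$ congruent to $b_j$, and put $\nu^\otimes(x)=\prod_j\nu(x_j)$. By Lemma
\ref{Basic}(3) and the prime number theorem,
\begin{equation}\label{dens}
\bbE_x1_A(x)\nu^\otimes(x)\geq2\delta_1,
\end{equation}
where $\delta_1>0$ depends only on $\delta$, $\gamma$ and the $a_j$.

\emph{The group.} Let $m=(m_1,m_2)$, where each $m_i$ ranges over $W$ times the
integers in $(M/2,M]$ and so has scale $\gamma$. Let $\cG$ be the set of maps
$\sigma(x,m)=x+P(x,m)$ such that $P_j\in\bbZ[x,m]$ has scale less than $a_j$ and
$P_j(x,0)=0$. We compose these maps in $x$, with $m$ as a parameter; $\cG$ is closed
under composition.

Let $T_1,\ldots,T_l\in\cG$ be the finitely many maps that add a single monomial to a
single coordinate. Changing the last coordinate first, we see that for a suitable fixed
ordering every $\sigma\in\cG$ equals $T_1^{c_1}\cdots T_l^{c_l}$, where the $c_i$ are
the coefficients of $P$. In particular, $\cG$ is a group. It acts faithfully on the
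polynomials $f(x,m)$ of scale at most $a_d$, and $f\circ\sigma-f$ is zero or has
smaller scale than $f$. So $\cG$ is a group of unitriangular matrices, and is
nilpotent.

Let $L$ be a common denominator of the coefficients of the $\Phi_i$. For
$\ell\in\bbZ$ put
$$n_\ell=L(\ell m_1+\ell^2m_2),\qquad g_i(\ell)=\Phi_i(\cdot,n_\ell)\in\cG.$$
Then $g_i(\ell)=T_1^{p_{i1}(\ell)}\cdots T_l^{p_{il}(\ell)}$ with integer polynomials
$p_{ij}$ vanishing at $0$. We claim that there are a finite set $S\subseteq\cG$ and an
integer $\ell_0$ such that
\begin{equation}\label{ramsey}
\parbox{0.82\textwidth}{every $E\subseteq S$ with $|E|\geq\delta_1|S|$ contains
$\sigma,g_1(\ell)\sigma,\ldots,g_k(\ell)\sigma$ for some $\sigma$ and some
$1\leq\ell\leq\ell_0$.}
\end{equation}
If not, take a left F\o lner sequence $S_r$ in $\cG$ and counterexamples
$E_r\subseteq S_r$ with $\ell_0=r$. Let $\cG$ act on $\{0,1\}^{\cG}$ by
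$(g\zeta)(\sigma)=\zeta(\sigma g)$. Let $\mu$ be a weak limit point of the
distributions of $\sigma1_{E_r}$, with $\sigma$ uniform in $S_r$. Then $\mu$ is
invariant, and $E=\{\zeta:\zeta(\mathrm{id})=1\}$ has measure at least $\delta_1$. Also
$\mu(E\cap\bigcap_ig_i(\ell)^{-1}E)=0$ for every $\ell\geq1$. This contradicts Theorem
\ref{Leib}.

\emph{The sampling measure.} Put
$$B(m)=\prod_{\ell=1}^{\ell_0}(\nu1_{\bbP})(n_\ell+1),\qquad\beta=\bbE_mB(m).$$
Theorem \ref{Lin} and Lemma \ref{Basic}(3) give $\beta\gg1$, while Lemmas
\ref{Basic}(2) and \ref{Corr}(1) give $\beta\ll1$. For a finite set $S'\subseteq\cG$,
let $\Pi_{S'}(x,m)$ be the product of $\nu(F(x,m))$ over the \emph{distinct}
polynomials $F$ that occur as a coordinate of an element of $S'$. These polynomials and
the $n_\ell+1$ form a separated family. Apply Proposition \ref{Key} with
$y=x_d,x_{d-1},\ldots,x_1$ in turn, where $\bt$ consists of $m$ and the earlier
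coordinates. We obtain
\begin{equation}\label{mass}
\bbE_{x,m}B\,\Pi_{S'}=\beta+o(1).
\end{equation}
If $S'$ contains the identity, then $\Pi_{S'}=\nu^\otimes\Pi'$, and every polynomial
occurring in $\Pi'$ involves $m$. The same argument applies to the family doubled in
$m$, and gives
$$\bbE_x\nu^\otimes(x)\big(\bbE_mB(m)\Pi'(x,m)-\beta\big)^2
=\beta^2-2\beta^2+\beta^2+o(1)=o(1).$$
Since $\bbE\nu^\otimes=1+o(1)$, the Cauchy--Schwarz inequality and \eqref{dens} yield
\begin{equation}\label{marg}
\bbE_{x,m}1_A(x)B\,\Pi_{S'}\geq2\delta_1\beta-o(1).
\end{equation}

\emph{Conclusion.} Let $\sigma\in S$. The map $x\mapsto\sigma(x,m)$ is a composition of
shifts, and $\Pi_S(x,m)=\Pi_{S\sigma^{-1}}(\sigma(x,m),m)$. So \eqref{marg} with
$S'=S\sigma^{-1}$ gives
$$\bbE_{x,m}1_A(\sigma(x,m))B\,\Pi_S\geq2\delta_1\beta-o(1).$$
Put $E(x,m)=\{\sigma\in S:\sigma(x,m)\in A\}$. Averaging over $\sigma$ and using
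\eqref{mass}, we find that
$$\bbE_{x,m}B\,\Pi_S\Big(\frac{|E(x,m)|}{|S|}-\delta_1\Big)\geq\delta_1\beta-o(1).$$
The pairs $(x,m)$ at which two elements of $S$ agree lie in the zero set of a nonzero
polynomial. They have density at most $N^{-\gamma+o(1)}$ and contribute $o(1)$. Hence
there is a pair $(x,m)$ at which $B(m)>0$, $|E(x,m)|\geq\delta_1|S|$, and the points
$\sigma(x,m)$, $\sigma\in S$, are distinct.

Take $\sigma$ and $\ell$ from \eqref{ramsey}, and set $x'=\sigma(x,m)$ and $n=n_\ell$.
Then $x'\in A$, and the points $\Phi_i(x',n)=(g_i(\ell)\sigma)(x,m)$ are distinct
elements of $A$. Finally, $1\leq n\leq N^{\gamma+o(1)}\leq N^\varepsilon$, and $n+1$ is
prime because $B(m)>0$.
\end{proof}

\section{Linear case}

We prove Proposition \ref{Key} by comparing $\nu$ with one of its tails. For the rest
of the paper put
$$\omega=\nu_I,\qquad u=\nu-\omega,\qquad K=\lfloor N^{\gamma/2}\rfloor,$$
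where $I$ is a large constant. By Lemma \ref{Basic}(2), $|u|\leq C_I\omega$ at every
integer that we encounter. This section provides the base of the induction. We first
show that $u$ is orthogonal to nilsequences. The level $D_0$ of the sieve works for
nilmanifolds of every step, which is why $\nu$ can be chosen once and for all.

\begin{lemma}\label{Orth}
Let $y$ and $Q\neq0$ be integers of size $N^{O(1)}$. Suppose that $\gcd(y,Q)$ has at
most $\log^2N$ divisors and no prime factor above $z_I$. Let $\cJ$ be an interval of
length comparable to $K$ on which $\bbE_{n\in\cJ}|u(y+Qn)|\ll1$. Then, for a fixed
nilmanifold and for $|\Psi|\leq1$ of bounded Lipschitz norm,
$$\bbE_{n\in\cJ}u(y+Qn)\Psi(g(n)\Gamma)=o(1),$$
uniformly in $y$, $Q$, $\Psi$ and $g$.
\end{lemma}

\begin{proof}
We may assume that $\cJ=[Y]$. Apply Theorem \ref{Nil}(3) with $B=CB_0$. Here $C$ is the
constant of Corollary \ref{TypeI}, and $B_0\geq6$ is so large that the complexities and
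Lipschitz norms of the pieces are at most $R^{B_0}/2$. The errors $O(1/\log Y)$
contribute $o(1)$. So it suffices to show, for each piece, that
$$\bbE_{n\in[Y']}u(y'+Q'n)\Psi'(g'(n)\Gamma')=o(1).$$
Here $y'\equiv y\pmod Q$, $Q'=qQ$ with $q\leq R$, and $Y'=N^{\gamma/2-o(1)}$. Since
$\gcd(y',Q')$ divides $q\gcd(y,Q)$, it has at most $R\log^2N$ divisors and no prime
factor above $z_I$. We split $\Psi'$ into a constant and a function $\Psi_0$ of mean
zero.

For the constant, Lemma \ref{Basic}(1) shows that the mean of $u(y'+Q'n)$ over $[Y']$
is within $O(D_0\log N/Y')=o(1)$ of its mean over a full period. By the Chinese
remainder theorem the latter equals
$$\bbE_n\omega(y'+Q'n)\cdot
\Big(\prod_{i<I}\frac{\bbE_n\theta_i(y'+Q'n)}{\bar\theta_i}-1\Big).$$
By \eqref{theta}, the first factor is
$\ll\log N\prod_{p\mid Q'}2\prod_{p\leq N}(1+1/p)=N^{o(1)}$. A prime $p>z_I$ divides
$y'+Q'n$ with probability $1/p$ if $p\nmid Q'$, and never if $p\mid Q'$. There are only
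$O_I(1)$ primes of the second kind. By \eqref{swap} the second factor is $O_I(1/z_I)$,
so the product is $o(1)$.

For $\Psi_0$, expand $u$ by Lemma \ref{Basic}(1). Given $e\leq D_0$, put
$e_0=\gcd(e,Q')$. The set $\{n:e\mid y'+Q'n\}$ is empty unless $e_0\mid\gcd(y',Q')$,
and in that case it is a residue class modulo $e/e_0$. There are at most $R\log^2N$
choices of $e_0$, and $D_0\leq(Y')^{1/2}$. Corollary \ref{TypeI} with
$\delta=R^{-B_0}$ therefore gives
$$\bbE_{n\in[Y']}u(y'+Q'n)\Psi_0(g'(n)\Gamma')\ll R^{1-B_0}\log^4N.$$
This is $o(1)$, because $R\gg\log N$ and $B_0\geq6$.
\end{proof}

\begin{lemma}\label{Cube}
Let $y$ be a variable of scale at least $\gamma$ that is coprime to $W$, and let
$q\in\bbZ[\bh]$ be a nonzero polynomial of scale at most $\gamma/4$ in further
variables $\bh$. Let $s\geq2$, and let $v_i^0,v_i^1$ range over $W[K]$ for
$1\leq i\leq s$. If $I$ is sufficiently large, then
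$$\bbE\prod_{\iota\in\{0,1\}^s}
u\big(y+q(\bh)(v_1^{\iota_1}+\cdots+v_s^{\iota_s})\big)=o(1).$$
\end{lemma}

\begin{proof}
Put $Q=Wq(\bh)$, $\cJ=[-(s+1)K,(s+1)K]$ and $f(n)=u(y+Qn)1_{\cJ}(n)$. Let
$\chi(n)=K^{-2}\max(K-|n|,0)$, the law of the difference of two independent elements of
$[K]$. Shift $y$ by $Qn-q(\bh)\sum_iv_i^0$, where $n$ has law $\chi$. Up to $o(1)$, the
average becomes
$$\bbE_{y,\bh}\sum_{n\in\bbZ,\ v\in\bbZ^s}\chi(n)\chi(v_1)\cdots\chi(v_s)
\prod_\iota f(n+\iota\cdot v).$$
The Fourier transform of $\chi$ is nonnegative and has integral $1/K$. Expand each
$\chi$, and absorb the resulting linear phases into $f(n)$ and the $f(n+v_i)$. By the
Gowers--Cauchy--Schwarz inequality, the inner sum is $O(\|f\|_{U^s(\cJ)}^{2^s})$.

Regard $(y,\bh)$ as random, and put $Z=\|\omega(y+Q\,\cdot)-1\|_{U^{2s}(\cJ)}$. Expand
$Z^{2^{2s}}$ as an average over the cubes contained in $\cJ$. The polynomials
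$y+q(\bh)(n+\iota\cdot v)$, with $n$ and $v$ now multiples of $W$, form a separated
family. A unit translation moves a proportion $O(1/K)$ of the cubes out of $\cJ$. So
Lemma \ref{Corr}(1) applies to every subfamily, and $\bbE Z^{2^{2s}}=o(1)$. Moreover,
$$\|f\|_{U^s(\cJ)}\ll1+Z\qquad\text{and}\qquad\bbE_{\cJ}|f|\ll1+Z.$$
Hence $\|f\|^{2^s}_{U^s(\cJ)}$ has bounded second moment, and it is enough to show that
it tends to $0$ in probability.

With probability $1-o(1)$ we have $Q\neq0$. For fixed $Q\neq0$, the expected number of
divisors of $\gcd(y,Q)$ is at most
$\sum_{e\mid Q}(1/e+N^{-\gamma+o(1)})\ll\log N$. The probability that one of the
$O_I(1)$ prime factors of $Q$ above $z_I$ divides $y$ is $o(1)$. So, with probability
$1-o(1)$, the hypotheses of Lemma \ref{Orth} hold and $Z=o(1)$. For such $(y,\bh)$,
Theorem \ref{Inv} applied to $f/C_I$ shows that $\|f\|_{U^s(\cJ)}=o(1)$.
\end{proof}

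The next lemma takes the place of the van der Corput inequality.

\begin{lemma}\label{CS}
Let $\Lambda=\bbE\prod_\alpha\psi_\alpha(F_\alpha)$, where the $F_\alpha$ are separated
and the $\psi_\alpha$ are real with $|\psi_\alpha|\leq\omega$. Let $\bv$ be a set of
variables. Form $\Lambda'$ by doubling the family in $\bv$, keeping $\psi_\alpha$ on
both copies when $F_\alpha$ involves $\bv$, and replacing $\psi_\alpha$ by $\omega$
when it does not. If $I$ is sufficiently large, then $0\leq\Lambda'\leq1+o(1)$ and
$\Lambda^2\leq\Lambda'+o(1)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the product of the $\omega(F_\alpha)$ that do not involve $\bv$, and let
$H$ be the product of the $\psi_\alpha(F_\alpha)$ that do. Then
$\Lambda'=\bbE\,\Omega(\bbE_{\bv}H)^2$ and $\Lambda^2\leq(\bbE\Omega)\Lambda'$. Now
apply Lemma \ref{Corr}(1).
\end{proof}

Let $y$ and $\bt$ be as in Proposition \ref{Key}. We allow in addition auxiliary
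variables $\bh$, each ranging over $W[N^{\gamma'}]$, where $0<\gamma'\leq\gamma/4$.
From now on $\deg$ denotes the total degree in $\bt$ alone, with $\deg0=0$.

\begin{definition}\label{Sys}
A {\bf system} is an average $\Lambda=\bbE\prod_\alpha\psi_\alpha(F_\alpha)$ over
$y,\bt,\bh$, where the $F_\alpha$ are separated, the $\psi_\alpha$ are real with
$|\psi_\alpha|\leq\omega$, and the following hold.
\begin{enumerate}
\item Each index is {\bf outer} or {\bf inner}. For an outer index,
$F_\alpha=ct_i+G$ for some $i$ and $c\neq0$, where $G$ involves neither $t_i$ nor $y$.
For an inner index, $F_\alpha=y+p_\alpha(\bt,\bh)$, where $p_\alpha$ has scale less
than that of $y$ and takes values divisible by $W$.
\item Each inner index is declared {\bf active} or {\bf passive}, and
$\psi_\alpha=\omega$ for the passive ones.
\item There is a distinguished active index $*$ with $\psi_*=u/C_I$, and
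$\deg(p_\alpha-p_*)\geq1$ for every other inner index $\alpha$.
\end{enumerate}
The {\bf degree} of the system is the maximum of $\deg(p_\alpha-p_*)$ over active
$\alpha$.
\end{definition}

The polynomials that we construct from a system will depend only on its polynomials and
their labels, and not on $\gamma'$, $I$, $N$ or the functions. We may therefore take
$\gamma'$ small and then $I$ large in terms of all of them. This is understood in every
statement about systems.

\begin{proposition}\label{Linear}
Every system of degree at most $1$ is $o(1)$.
\end{proposition}

\begin{proof}
After the shift $y\mapsto y-p_*$ we may assume that $p_*=0$. Number the other active
indices $1,\ldots,s-2$, so that $s\geq2$. For each such $\alpha$, the polynomial
$p_\alpha$ has degree $1$. Choose a variable $t_{i(\alpha)}$ whose coefficient
$c_\alpha\in\bbZ[\bh]$ in $p_\alpha$ is nonzero. Put $q=\prod_\alpha c_\alpha$, and take
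$\gamma'$ so small that $q$ has scale at most $\gamma/4$.

Introduce variables $v_1,\ldots,v_s$ ranging over $W[K]$, and make the shifts
$$y\mapsto y+q\,(v_1+\cdots+v_s),\qquad
t_{i(\alpha)}\mapsto t_{i(\alpha)}-\frac{q}{c_\alpha}v_\alpha
\quad(1\leq\alpha\leq s-2).$$
Their scales are at most $3\gamma/4$, so they change $\Lambda$ by $o(1)$. The family is
still separated, since the shifts define an automorphism of the polynomial ring and
preserve the form described in Definition \ref{Sys}(1) for outer indices. After the
shifts:
\begin{itemize}
\item the distinguished polynomial is $y+q(v_1+\cdots+v_s)$;
\item the active polynomial $F_\alpha$ does not involve $v_\alpha$;
\item no outer polynomial involves $v_s$;
\item every polynomial except the distinguished one involves $\bt$.
\end{itemize}

Apply Lemma \ref{CS} to $v_1,\ldots,v_s$ in turn. The distinguished factor is doubled
each time. Every copy of any other factor has had its function replaced by $\omega$ by
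the end, and it still involves $\bt$. Therefore
$$\Lambda^{2^s}\leq C_I^{-2^s}\,\bbE\prod_{\iota\in\{0,1\}^s}
u\Big(y+q\sum_iv_i^{\iota_i}\Big)\prod_F\omega(F)+o(1),$$
where each $F$ involves $\bt$ and the whole family is separated. Lemma \ref{Corr}(2)
with $\bv=\bt$ removes the factors $\omega(F)$. What remains is $o(1)$ by Lemma
\ref{Cube}.
\end{proof}

\section{Non-linear case}

We now reduce an arbitrary system to one of degree at most $1$. The {\bf leading form}
of a polynomial of positive degree is its homogeneous part of top degree in $\bt$, with
coefficients in $\bbZ[\bh]$. A {\bf base} of a system of degree $D$ is an active
polynomial $p_0$ with $\deg(p_0-p_*)=D$. The {\bf weight} of the system with respect to
$p_0$ is the sequence $(\lambda_1,\lambda_2,\ldots)$, where $\lambda_l$ is the number of
distinct leading forms of degree $l$ among the differences $p_\alpha-p_0$ with $\alpha$
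active. We compare two weights at the last entry where they differ. This is a
well-ordering. Outer and passive indices play no part in the weight.

\subsection{Inductive systems}
Let $\Lambda$ be a system of degree $D\geq2$ with base $p_0$, and put
$\tilde p_\alpha=p_\alpha-p_0$. Introduce new auxiliary variables
$\bv=(v_1,\ldots,v_r)$ of scale $\gamma'$. Make the shift $y\mapsto y-p_0$, then the
shifts $\bt\mapsto\bt+\bv$, and then apply Lemma \ref{CS} to $\bv$. Call the resulting
average $\Lambda'$. Its factors are as follows.
\begin{itemize}
\item An outer polynomial $F_\alpha$ gives two outer polynomials
$F_\alpha(\bt+\bv^0)$ and $F_\alpha(\bt+\bv^1)$.
\item An inner index with $\deg\tilde p_\alpha=0$ gives one index, with polynomial
$y+\tilde p_\alpha$ and function $\omega$. We declare it passive.
\item Any other inner index gives two, with polynomials
$y+\tilde p_\alpha(\bt+\bv^0)$ and $y+\tilde p_\alpha(\bt+\bv^1)$. They keep its
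function and its status.
\end{itemize}
We distinguish the index with $p_*'=\tilde p_*(\bt+\bv^0)$.

\begin{lemma}\label{Step}
The average $\Lambda'$ is a system, and $\Lambda^2\leq\Lambda'+o(1)$.
\end{lemma}

\begin{proof}
The inequality follows from Lemma \ref{CS}. Shifts and doubling keep the family
separated. Taking differences and translating $\bt$ by variables of smaller scale do not
increase scales, and they preserve divisibility by $W$. It remains to check Definition
\ref{Sys}(3). If an inner polynomial $p'$ of $\Lambda'$ comes from an index
$\alpha\neq*$, then $p'-p'_*$ becomes $p_\alpha-p_*$ on setting $\bv^0=\bv^1=0$. So its
degree is positive. For the second copy of $*$, the difference
$\tilde p_*(\bt+\bv^1)-\tilde p_*(\bt+\bv^0)$ has degree $D-1\geq1$.
\end{proof}

\begin{example}
Suppose that the active polynomials are $p_0=0$, $p_*=t_1t_2$ and $t_2^2$. The weight
is $(0,2)$. Polynomials of this kind arise from the configuration $(p,q)$, $(p+n,q)$,
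$(p,q+np)$, with $t_1$ standing for the first coordinate and $t_2$ for the step. The
active polynomials of $\Lambda'$ are $(t_1+v_1^i)(t_2+v_2^i)$ and $(t_2+v_2^i)^2$ for
$i=0,1$. With respect to the base $(t_2+v_2^0)^2$, the leading forms are
$2(v_2^1-v_2^0)t_2$ and $t_1t_2-t_2^2$. The new weight is $(1,1)<(0,2)$.
\end{example}

\subsection{Reduction of weight}

\begin{proposition}\label{Weight}
The system $\Lambda'$ has a base with respect to which its weight is less than the
weight of $\Lambda$ with respect to $p_0$.
\end{proposition}

\begin{proof}
The active polynomials of $\Lambda'$ have degrees between $1$ and $D$, and
$\deg p'_*=D$. Translation does not change leading forms. So their leading forms are
exactly those counted by the weight $(\lambda_l)$ of $\Lambda$. Let $l_0$ be the least
of their degrees. Among the active polynomials of degree $l_0$, choose $p_0'$ to
maximize $\deg(p_0'-p_*')$.

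This is a base. If $l_0<D$, then $\deg(p'_0-p'_*)=D$, which is the largest possible
value. If $l_0=D$, then we have maximized over all active polynomials.

Let $p'$ be active. If $\deg p'>l_0$, then $p'-p_0'$ has the same leading form as $p'$.
If $\deg p'=l_0$ and the leading forms of $p'$ and $p_0'$ differ, then the leading form
of $p'-p_0'$ is their difference. In the remaining case $\deg(p'-p'_0)<l_0$. Thus the
new weight has the entries $\lambda_l$ for $l>l_0$, and the entry $\lambda_{l_0}-1$ at
$l_0$.
\end{proof}

\subsection{PET-induction}

\begin{proposition}\label{PET}
Every system is $o(1)$.
\end{proposition}

\begin{proof}
Choose any base. As long as the degree is at least $2$, pass from $\Lambda$ to
$\Lambda'$ and take the base given by Proposition \ref{Weight}. The weights strictly
decrease, so after some number $j$ of steps we reach a system $\Lambda^{(j)}$ of degree
at most $1$. The finitely many families of polynomials met on the way depend only on the
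initial one. Choose $\gamma'$ as Proposition \ref{Linear} requires for $\Lambda^{(j)}$.
Then choose $I$ large enough for that proposition and for each use of Lemma \ref{Step}.
We obtain $\Lambda^{2^j}\leq\Lambda^{(j)}+o(1)=o(1)$.
\end{proof}

\subsection{Reduction to systems}

\begin{proof}[Proof of Proposition \ref{Key}]
The polynomials $G_\alpha$ and $y+p_i$ together form a separated family. Write each
factor $\nu(y+p_i)$ as $\omega(y+p_i)+u(y+p_i)$ and expand the product. We have
$|\psi_\alpha|\leq C_I\omega$ and $|u|\leq C_I\omega$. So a term containing at least one
factor $u$ is a power of $C_I$ times a system. In this system the $G_\alpha$ are outer,
all the $y+p_i$ are active, and one factor $u$ is distinguished. There are finitely many
such terms and their polynomials do not depend on $I$. Hence for a single large $I$ all
of them are $o(1)$, by Proposition \ref{PET}.

The remaining term is $\bbE\,B(\bt)\prod_i\omega(y+p_i(\bt))$. By Lemma \ref{Corr}(2)
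with $\bv=\{y\}$, it equals $\bbE B+o(1)$. This proves Proposition \ref{Key}, and with
it Theorem \ref{Main}.
\end{proof}

\begin{thebibliography}{LMPP}

\bibitem[Be]{Be} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems
\textbf{7} (1987), 337--349.

\bibitem[BL]{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der
Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. \textbf{9} (1996), 725--753.

\bibitem[BLZ]{BLZ} V. Bergelson, A. Leibman and T. Ziegler, \emph{The shifted primes and
the multidimensional Szemer\'edi and polynomial van der Waerden theorems},
arXiv:1007.1839.

\bibitem[BST]{BST} P.-Y. Bienvenu, X. Shao and J. Ter\"av\"ainen, \emph{A transference
principle for systems of linear equations, and applications to almost twin primes},
arXiv:2106.09001.

\bibitem[CMT]{CMT} B. Cook, \'A. Magyar and T. Titichetrakun, \emph{A multidimensional
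Szemer\'edi theorem in the primes via combinatorics}, Ann. Comb. \textbf{22} (2018),
711--768.

\bibitem[DK]{DK} P. Dodos and V. Kanellopoulos, \emph{Uniformity norms, their weaker
versions, and applications}, Acta Arith. \textbf{203} (2022), 251--270.

\bibitem[FH]{FH} K. Ford and H. Halberstam, \emph{The Brun--Hooley sieve}, J. Number
Theory \textbf{81} (2000), 335--350.

\bibitem[FZ]{FZ} J. Fox and Y. Zhao, \emph{A short proof of the multidimensional
Szemer\'edi theorem in the primes}, Amer. J. Math. \textbf{137} (2015), 1139--1145.

\bibitem[GT1]{GT1} B. Green and T. Tao, \emph{The primes contain arbitrarily long
arithmetic progressions}, Ann. of Math. \textbf{167} (2008), 481--547.

\bibitem[GT2]{GT2} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math.
\textbf{171} (2010), 1753--1850.

\bibitem[GT3]{GT3} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial
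orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem[GT4]{GT4} B. Green and T. Tao, \emph{The M\"obius function is strongly
orthogonal to nilsequences}, Ann. of Math. \textbf{175} (2012), 541--566.

\bibitem[GTZ]{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the
Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem[Ho]{Ho} C. Hooley, \emph{On an almost pure sieve}, Acta Arith. \textbf{66}
(1994), 359--368.

\bibitem[HK]{HK} B. Host and B. Kra, \emph{Convergence of polynomial ergodic averages},
Israel J. Math. \textbf{149} (2005), 1--19.

\bibitem[J]{J} M. C. R. Johnson, \emph{Convergence of polynomial ergodic averages of
several variables for some commuting transformations}, Illinois J. Math. \textbf{53}
(2009), 865--882.

\bibitem[LL]{LL} A. Le and T. H. L\^e, \emph{Multidimensional configurations in the
primes with shifted prime steps}, arXiv:1903.08715.

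\bibitem[LW]{LW} T. H. L\^e and J. Wolf, \emph{Polynomial configurations in the primes},
arXiv:1210.4659.

\bibitem[Le1]{Le1} A. Leibman, \emph{Multiple recurrence theorem for measure preserving
actions of a nilpotent group}, Geom. Funct. Anal. \textbf{8} (1998), 853--931.

\bibitem[Le2]{Le2} A. Leibman, \emph{Convergence of multiple ergodic averages along
polynomials of several variables}, Israel J. Math. \textbf{146} (2005), 303--315.

\bibitem[LMPP]{LMPP} A. Lott, \'A. Magyar, G. Petridis and J. Pintz, \emph{Polynomial
configurations in dense subsets of the prime lattice}, arXiv:2504.14424.

\bibitem[Ma]{Ma} L. Matthiesen, \emph{Correlations of the divisor function}, Proc. Lond.
Math. Soc. \textbf{104} (2012), 827--858.

\bibitem[ST]{ST} X. Shao and J. Ter\"av\"ainen, \emph{The Bombieri--Vinogradov theorem
for nilsequences}, arXiv:2006.05954.

\bibitem[TZ1]{TZ1} T. Tao and T. Ziegler, \emph{The primes contain arbitrarily long
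polynomial progressions}, Acta Math. \textbf{201} (2008), 213--305.

\bibitem[TZ2]{TZ2} T. Tao and T. Ziegler, \emph{A multi-dimensional Szemer\'edi theorem
for the primes via a correspondence principle}, Israel J. Math. \textbf{207} (2015),
203--228.

\end{thebibliography}

\end{document}
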